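# Finite-dimensional proper geodesic Ptolemy spaces are CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a locally compact geodesic metric space of finite topological dimension is CAT(0) if and only if it satisfies the Ptolemy inequality. If geodesics are extendable, no assumption on the dimension is needed. This settles a question of Foertsch–Schroeder and Miao–Schroeder in all finite dimensions and for all geodesically complete spaces. We also prove the corresponding characterization of CAT($\kappa$) spaces for $\kappa<0$.

## 1. Introduction

Write $|xy|$ for the distance in a metric space. Put $s_0(t)=t$, and $s_\kappa(t)=\sinh(\sqrt{-\kappa}\,t/2)$ for $\kappa<0$. A metric space is $\mathrm{PT}_\kappa$ if all quadruples satisfy
$$s_\kappa(|xy|)\,s_\kappa(|zw|)\le s_\kappa(|xz|)\,s_\kappa(|yw|)+s_\kappa(|xw|)\,s_\kappa(|yz|).$$
The $\mathrm{PT}_0$ spaces are called *Ptolemy spaces*. Every CAT($\kappa$) space is $\mathrm{PT}_\kappa$ [MS2, Proposition 3.1]. Foertsch, Lytchak and Schroeder [FLS] constructed geodesic Ptolemy spaces that are not CAT(0), but their examples are not locally compact. This left the following problem [FS2, MS1].

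> **Question.** Is every proper geodesic Ptolemy space CAT(0)?

**Previous results.** Positive answers were known under additional structural assumptions:

- for normed spaces (Schoenberg [S]);
- for Riemannian and Finsler manifolds (Kay [Ka], Buckley–Falk–Wraith [BFW]);
- for a class of metric simplicial complexes (Buckley–McDougall–Wraith [BMW]);
- for Busemann convex spaces [FLS].

General proper geodesic Ptolemy spaces were known to be uniquely geodesic [FLS] and strictly distance convex [FS2]. For topological manifolds there were two rigidity theorems. A geodesic Ptolemy manifold with a proper cocompact isometric action of a virtually polycyclic group is Euclidean [FS2]. A geodesic Ptolemy space homeomorphic to $\mathbb R\times[0,1]$ and bounded by parallel lines is a flat strip [MS1]. To my knowledge, the Question was open even for spaces homeomorphic to the plane. Its analogue for $\kappa<0$ is described in [MS2] as completely open.

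**New results.**

**Theorem A.** *Let $X$ be a geodesic metric space in which every point has a neighbourhood of finite covering dimension.*

1. *If $X$ is locally compact, then $X$ is CAT(0) if and only if it is Ptolemy.*
2. *If $\kappa<0$, then $X$ is CAT($\kappa$) if and only if it is $\mathrm{PT}_\kappa$.*

**Theorem B.** *Let $\kappa\le0$. Let $X$ be a locally compact geodesic space in which every nonconstant geodesic segment extends to a line. Then $X$ is CAT($\kappa$) if and only if it is $\mathrm{PT}_\kappa$.*

Thus every geodesic Ptolemy metric on a topological manifold, with or without boundary, or on a locally finite polyhedron is CAT(0). The same holds for proper geodesic Ptolemy spaces of finite Hausdorff dimension. The theorem of [MS1] becomes a special case of the CAT(0) flat strip theorem.

The motivation in [FS2, MS1] was that Bourdon and Hamenstädt metrics on boundaries of CAT($-1$) spaces are Ptolemy [FS1]. By Theorem A, such a metric on the boundary of a proper CAT($-1$) space is CAT(0) whenever it is geodesic and finite-dimensional.

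Local compactness cannot be dropped from Theorem A(1), even in dimension one (Section 7). I do not settle the Question for infinite-dimensional spaces that are not geodesically complete.

**Outline.** We encode the dimension bound in a Helly-type property. This property survives ultralimits, and the bound drops by one on level sets of affine functions, which permits an induction. Given a point $x$ on one side of a triangle, we pass to iterated rescaled limits at $x$. In one of them we find a Euclidean flat on which the distance functions to the three vertices become linear functions of norm one. On this flat, the Ptolemy inequality for two vertices and two infinitesimally close points becomes the law of cosines inequality.

## 2. Preliminaries

By scaling we assume $\kappa\in\{0,-1\}$, and we write $s=s_\kappa$ and $d_p=|p\,\cdot|$. Geodesics are minimizing and have constant speed. Rays and lines have unit speed. A subset is *convex* if it contains every geodesic between two of its points. A function is *convex*, or *affine*, if it is so along every geodesic. All ultralimits are taken along a fixed nonprincipal ultrafilter $\omega$.

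We use the following published results.

- **[FLS, Theorem 1.2]** A proper geodesic Ptolemy space is uniquely geodesic.
- **[HL, Theorem 1.1]** A geodesic space whose affine functions separate points is isometric to a convex subset of a normed space.
- **[S]** A normed space that is Ptolemy is an inner product space.
- **[BH, II.2.14]** A CAT(0) space covered by mutually parallel lines is a product $\mathbb R\times F$, in which these lines are the $\mathbb R$-fibres.
- **[HW, Theorem VI.4]** If $K$ is a compact metric space with $\dim K\le n$, then every continuous map from a closed subset of $K$ to $S^n$ extends continuously to $K$.

The idea of combining [HL] with [S] comes from [FS2, MS1].

**Lemma 2.1.** *In a geodesic $\mathrm{PT}_\kappa$ space $X$, every $d_p$ is convex. If $\kappa=-1$, or if $X$ is compact, then geodesics are unique and depend continuously on their endpoints.*

*Proof.* Let $\kappa=0$. For $z$ on a geodesic from $x$ to $y$, the inequality $|pz||xy|\le|px||zy|+|py||xz|$ is the convexity of $d_p$. If $X$ is compact, uniqueness is [FLS], and continuity follows from the Arzelà–Ascoli theorem.

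Let $\kappa=-1$. For a midpoint $m$ of $x,y$, the $\mathrm{PT}_{-1}$ inequality gives
$$s(|pm|)\le\frac{s(|px|)+s(|py|)}{2\cosh(|xy|/4)}=s\Big(\frac{|px|+|py|}2\Big)\frac{\cosh((|px|-|py|)/4)}{\cosh(|xy|/4)}.\tag{1}$$
Hence $d_p$ is convex.

Now let $|xy|=2r$, and let $m'$ be a midpoint of $x',y'$, where $|xx'|,|yy'|\le\varepsilon$. Then $|xm'|,|ym'|\le r+2\varepsilon$. If $r=0$, this says $|mm'|\le2\varepsilon$. If $r>0$, choose a midpoint $z$ of $m,m'$ and a point $p\in\{x,y\}$ with $|pz|\ge r$. Applying (1) to $z$ gives
$$\cosh(|mm'|/4)\le s(r+2\varepsilon)/s(r).$$
So midpoints, and therefore geodesics, are unique and depend continuously on the endpoints. ∎

### A Helly property

In a geodesic space put $S(z_0)=\{z_0\}$. Inductively, let $S(z_0,\dots,z_k)$ be the union of all geodesics from $z_0$ to points of $S(z_1,\dots,z_k)$.

**Definition.** A geodesic space has *property $(H_n)$* if for all points $z_0,\dots,z_{n+1}$,
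$$\bigcap_{i=0}^{n+1}S(z_0,\dots,\widehat{z_i},\dots,z_{n+1})\neq\emptyset .$$
Let $\mathcal C_n$ be the class of nonempty geodesic Ptolemy spaces with property $(H_n)$.

**Lemma 2.2.**

1. *Property $(H_n)$ passes to rescalings, convex subsets and pointed ultralimits.*
2. *If $Y\in\mathcal C_n$ with $n\ge1$, and $f$ is a nonconstant affine function on $Y$, then every nonempty level set of $f$ belongs to $\mathcal C_{n-1}$.*
3. *Let $Y$ be uniquely geodesic, with geodesics depending continuously on their endpoints. If all compact subsets of $Y$ have dimension at most $n$, then $Y$ has property $(H_n)$.*

*Proof.* (1) Only ultralimits need comment. Every $z\in S(z_0,\dots,z_k)$ satisfies $|zz_0|\le\sum_i|z_iz_{i+1}|$, so the common points in the approximating spaces define a point of the ultralimit. Ultralimits of geodesics are geodesics. By induction on $k$, the relation $z\in S(z_0,\dots,z_k)$ therefore passes to the limit.

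(2) We may assume that the level set is $\{f=0\}$, which is convex. Take $z_1,\dots,z_{n+1}$ in it, choose $z_0$ with $f(z_0)\ne0$, and let $z$ be a common point given by $(H_n)$. Since $z\in S(z_1,\dots,z_{n+1})$, we have $f(z)=0$. For each $i\ge1$, the point $z$ lies on a geodesic from $z_0$ to some $y\in S(z_1,\dots,\widehat{z_i},\dots,z_{n+1})$. On this geodesic $f$ vanishes only at $y$, so $z=y$. This proves $(H_{n-1})$.

(3) This is the usual topological argument for Helly's theorem; compare [Kl, I]. Let $\Delta$ be the standard $(n+1)$-simplex, with facets $\Delta_i=\{t_i=0\}$. Start with $z_{n+1}$ and take geodesic cones from $z_n,\dots,z_0$ in turn. This gives a continuous map $\sigma:\Delta\to Y$ with
$$F_i:=\sigma(\Delta_i)\subset S(z_0,\dots,\widehat{z_i},\dots,z_{n+1}).$$
Suppose that the compact sets $F_i$ have no common point. Then
$$\psi(y)=\frac{(\operatorname{dist}(y,F_i))_i}{\sum_i\operatorname{dist}(y,F_i)}$$
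defines a continuous map $\bigcup F_i\to\partial\Delta$ with $\psi(F_i)\subset\Delta_i$. By [HW] it extends to a map $\psi:\sigma(\Delta)\to\partial\Delta$.

The map $\psi\circ\sigma:\Delta\to\partial\Delta$ preserves every facet, so its restriction to $\partial\Delta$ is homotopic to the identity. This is impossible, because $\partial\Delta$ is not contractible. ∎

The core of the paper is the following statement, which assumes neither compactness nor completeness.

**Theorem C.** *Every space in $\mathcal C_n$ is CAT(0).*

We argue by induction on $n$. A space in $\mathcal C_0$ is a point. **From now on we fix $n\ge1$ and assume that every space in $\mathcal C_{n-1}$ is CAT(0).** The induction is completed in Section 6.

## 3. Unique geodesics and potentials

The next lemma is the computation of [MS1, Section 4], with an ultrapower in place of compactness.

**Lemma 3.1.** *Let $Y$ be a geodesic Ptolemy space. Suppose that a geodesic from $x$ to $y\neq x$ lies in a metric sphere. Then $x$ and $y$ have two distinct midpoints in the ultrapower $Y^\omega$.*

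*Proof.* Let the sphere have centre $p$ and radius $r$. Let $m$ be the midpoint of the given geodesic, and put $a=|xy|/2$. For $0<t<\min(a,r)$, choose $x_t$ and $y_t$ on geodesics from $x$ and $y$ to $p$, with $|xx_t|=|yy_t|=t$. Put
$$L=|x_ty_t|,\qquad M=|x_tm|+|my_t|\ge L.$$
The Ptolemy inequality for $p,x_t,m,y_t$ gives $rL\le(r-t)M$. Hence
$$M-L\ge tL/r.\tag{2}$$

By continuity, a geodesic from $x_t$ to $y_t$ contains a point $w_t$ with $|xw_t|=|yw_t|$. This common distance is at least $a$. The Ptolemy inequality for $x,x_t,w_t,m$ therefore gives
$$a|x_tm|\le t|mw_t|+a|x_tw_t|.$$
Adding the corresponding inequality for $y$, we get $a(M-L)\le2t|mw_t|$. Together with (2), this yields
$$|mw_t|\ge\frac{aL}{2r}\longrightarrow\frac{a^2}r\qquad(t\to0).$$
Also $|xw_t|+|yw_t|\le L+2t\to2a$. So the sequence $(w_{1/j})$ defines a midpoint of $x,y$ in $Y^\omega$ different from $m$. ∎

**Lemma 3.2.** *Every $Y\in\mathcal C_n$ is uniquely geodesic, and no sphere in $Y$ contains a nonconstant geodesic.*

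*Proof.* Let $x\ne y$. The set $I=\{d_x+d_y\le|xy|\}$ is convex. On $I$ the function $d_x=|xy|-d_y$ is affine and nonconstant. The set $M_Y(x,y)$ of midpoints is one of its level sets. So $M_Y(x,y)$ is convex, and it is CAT(0) by Lemma 2.2 and the induction hypothesis. The same holds for $M_{Y^\omega}(x,y)$.

Suppose that $m\ne m'$ lie in $M_Y(x,y)$. A geodesic joining them lies in a sphere about $x$. By Lemma 3.1, they have two midpoints in $Y^\omega$. Both lie in the convex CAT(0) subset $M_{Y^\omega}(x,y)$, a contradiction.

Thus all spaces in $\mathcal C_n$, including $Y^\omega$, are uniquely geodesic. The second assertion now follows from Lemma 3.1. ∎

**Definition.** A *potential* is a convex $1$-Lipschitz function $b$ such that every point is the origin of a ray $\rho$ with $b(\rho(t))=b(\rho(0))-t$. Such a ray is called a *$b$-ray*.

A *rescaled limit* of a geodesic space $Y$ is a pointed ultralimit $Y'=\lim_\omega(\lambda_jY,y_j)$, with arbitrary $\lambda_j>0$ and $y_j\in Y$. The *blow-up at $y$* is the case $\lambda_j=j$, $y_j=y$. A Lipschitz function $f$ on $Y$ induces the function
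$$f'((z_j))=\lim_\omega\lambda_j\big(f(z_j)-f(y_j)\big)$$
on $Y'$. The map $f\mapsto f'$ is linear and does not increase Lipschitz constants.

Suppose that $Y'\in\mathcal C_n$, as is automatic when $Y\in\mathcal C_n$. By Lemma 3.2, every geodesic segment in $Y'$ is an ultralimit of geodesics. So convex Lipschitz functions induce convex functions. Taking limits of rays, we see that potentials induce potentials. Similarly, if $p\ne y$ and $d_p$ is convex, then $d_p$ induces a potential on the blow-up at $y$: its rays arise as limits of geodesics to $p$.

**Lemma 3.3.** *Let $b$ be a potential on $Y\in\mathcal C_n$, and let $\rho_1,\rho_2$ be $b$-rays.*

1. *We have $|\rho_1(t)\rho_2(t)|=o(t)$ as $t\to\infty$.*
2. *If $f$ is convex and Lipschitz, and $f\circ\rho_1$ is affine with slope $\sigma$, then $f(\rho_2(t))-\sigma t$ is nonincreasing.*

*Proof.* (1) Suppose that $|\rho_1(t_j)\rho_2(t_j)|\ge\varepsilon t_j$ for some $\varepsilon>0$ and $t_j\to\infty$. Consider $\lim_\omega(t_j^{-1}Y,\rho_1(0))$, with base point $o$. The points $x_i=(\rho_i(t_j))_j$ are distinct and satisfy $|ox_i|=1$ and $b'(x_i)=-1$.

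On the geodesic between them, convexity gives $d_o\le1$ and $b'\le-1$. Since $b'(o)=0$, the second inequality implies $d_o\ge1$. So this geodesic lies in a sphere, contrary to Lemma 3.2.

(2) By (1), the convex function $f(\rho_2(t))-\sigma t$ is $o(t)$. It is therefore nonincreasing. ∎

## 4. Framed flats

Let $Y\in\mathcal C_n$. A *framed $k$-flat* in $Y$ is a subset $V$, identified isometrically with Euclidean $\mathbb R^k$, together with a potential $c_v$ on $Y$ for each unit vector $v\in V$, such that
$$c_v=-\langle v,\cdot\rangle\ \text{ on }V,\qquad e_v:=c_v+c_{-v}\ge0\ \text{ on }Y.$$
We allow $k=0$. A function $f\ge0$ vanishing on $V$ is *sharp along $V$* if $f\ge\delta\operatorname{dist}(\cdot,V)$ for some $\delta>0$.

We record four simple facts.

**(F1)** Suppose that $Y$ contains an isometric copy of a closed Euclidean $k$-ball, with centre $z$ and radius $r>0$. In the blow-up at $z$, this ball becomes a framed $k$-flat. One takes for $c_v$ the potential induced by $d_{z+rv}$. The triangle inequality gives $e_v\ge0$.

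**(F2)** In a rescaled limit with base points in $V$, a framed flat $V$ induces a framed flat $V'$ of the same dimension. A function that is linear on $V$ induces the same linear function on $V'$.

**(F3)** Let $f\ge0$ be Lipschitz and vanish on $V$. If $f$ is not sharp, then some rescaled limit as in (F2) contains a point $w\notin V'$ with $f'(w)=0$. To see this, choose $w_j\notin V$ with $f(w_j)/\operatorname{dist}(w_j,V)\to0$. Rescale by $1/\operatorname{dist}(w_j,V)$ at a point of $V$ nearest to $w_j$.

**(F4)** If $f$ is convex and Lipschitz and $f|_V=\langle a,\cdot\rangle$, then $f(\rho(t))-\langle a,v\rangle t$ is nonincreasing along every $c_v$-ray $\rho$. This is Lemma 3.3(2), since $t\mapsto tv$ is a $c_v$-ray.

The next lemma is the main estimate.

**Lemma 4.1.** *Let $V$ be a framed flat in $Y\in\mathcal C_n$. Suppose that a finite, possibly empty, sum $E=e_{v_1}+\dots+e_{v_m}$ is sharp along $V$. If $b$ is a potential with $b|_V=\langle a,\cdot\rangle$, then $\|a\|=1$.*

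*Proof.* Clearly $\|a\|\le1$. Suppose that $\|a\|<1$. Put $g=b+\|a\|c_{a/\|a\|}$, or $g=b$ if $a=0$. Then $g$ is convex, $2$-Lipschitz and zero on $V$.

Let $w_0$ be the point at time $1$ on a $b$-ray from $0\in V$. Then $g(w_0)\le\|a\|-1<0$. Hence the set
$$C=\{g\le\|a\|-1\}\cap\{E\le E(w_0)\}$$
is nonempty. Its points have distance at least $(1-\|a\|)/2$ from $V$. By sharpness, their distances from $V$ are bounded above by some $D<\infty$, and
$$\mu:=\inf_CE>0.$$
By (F4), the function $g$ and every summand of $E$ are nonincreasing along every $c_v$-ray. In particular, such a ray stays in $C$ if it starts there.

Fix $\eta>0$ and choose $w\in C$ with $E(w)<\mu+\eta$. We claim that
$$e_v(w)\le2\eta\qquad\text{for each }v\in\{v_1,\dots,v_m\}.\tag{3}$$
This gives $\mu\le2m\eta$ for all $\eta>0$, which is the desired contradiction.

To prove (3), let $z\in V$ satisfy $|wz|\le D$. For $T>0$ put $z_\pm=z\pm Tv$, and let $w_\pm$ be the point at time $T$ on a $c_{\pm v}$-ray from $w$. Then $w_\pm\in C$. From $w$ to $w_\pm$ no summand of $E$ increases, and their sum drops by less than $\eta$. Thus
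$$e_v(w_\pm)>e_v(w)-\eta.\tag{4}$$

Next we bound $|w_\pm z_\pm|$. Choose $y\in V$ with $|w_+y|\le D$. For every unit vector $u\in V$, (F4) gives
$$-\langle u,y\rangle-D\le c_u(w_+)\le c_u(w)-T\langle u,v\rangle\le-\langle u,z_+\rangle+D.$$
Hence $\|z_+-y\|\le2D$, and so $|w_+z_+|\le3D$. In the same way $|w_-z_-|\le3D$.

Put $\alpha_\pm=c_{\pm v}(w)-c_{\pm v}(z)-\eta$. These numbers do not depend on $T$, and $\alpha_++\alpha_-=e_v(w)-2\eta$. By (4),
$$c_v(w_-)=e_v(w_-)-c_{-v}(w)+T>c_v(w)+T-\eta.$$
Since $c_v(z_+)=c_v(z)-T$ and $c_v$ is $1$-Lipschitz, we obtain $|w_-z_+|\ge2T+\alpha_+$. Symmetrically, $|w_+z_-|\ge2T+\alpha_-$.

For large $T$, the Ptolemy inequality now gives
$$(2T+\alpha_+)(2T+\alpha_-)\le|w_-w_+|\,|z_-z_+|+|w_-z_-|\,|w_+z_+|\le4T^2+9D^2.$$
Letting $T\to\infty$, we get $\alpha_++\alpha_-\le0$. This is (3). ∎

## 5. Linearizing three potentials

**Proposition 5.1.** *Let $b,b_+,b_-$ be potentials on $Y\in\mathcal C_n$. Suppose that $b_++b_-$ is nonnegative and vanishes somewhere. Then there are unit vectors $u,u_+$ in a Euclidean space such that, with $u_-=-u_+$,*
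$$\|\alpha u+\beta u_\pm\|\le\operatorname{Lip}(\alpha b+\beta b_\pm)\qquad\text{for all }\alpha,\beta\in\mathbb R.$$

*Proof.* Define a *model* to be a space $Z\in\mathcal C_n$ with potentials $h,h_+,h_-$ such that $e:=h_++h_-\ge0$ and
$$\operatorname{Lip}(\alpha h+\beta h_\pm)\le\operatorname{Lip}(\alpha b+\beta b_\pm)\qquad\text{for all }\alpha,\beta.$$
The given data form a model. A rescaled limit of a model, with base points in $\{e=0\}$, is again a model.

In a model put $Z_0=\{e=0\}$. This set is convex, and $h_+=-h_-$ is affine on it. Since $h_-$ is $1$-Lipschitz, $e$ is nonincreasing along $h_+$-rays. So, whenever $Z_0$ is nonempty, $h_+$ restricts to a potential on $Z_0$. In particular it is nonconstant there. By Lemma 2.2 and the induction hypothesis,
$$\text{the level sets of }h_+|_{Z_0}\text{ are CAT}(0).\tag{5}$$
Moreover, a framed flat of $Z$ contained in $Z_0$ is also a framed flat of the space $Z_0$. Indeed, by (F4) the $c_v$-rays starting in $Z_0$ stay in $Z_0$.

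Let $N\ge0$ be the largest integer such that some model contains a Euclidean $N$-ball on which $e=0$ and $h_+$ is constant. Here a $0$-ball is a point. Such a ball is convex by Lemma 3.2, so it has property $(H_n)$. The facets of a Euclidean $(n+1)$-simplex have no common point. Therefore $N$ exists, and $N\le n$.

**Step 1: an injectivity statement.** *Let $Z$ be any model with a framed $N$-flat $W$ on which $h_+=h_-=0$. Let $v_1,\dots,v_N$ be an orthonormal basis of $W$, and put*
$$E=\sum_{i=1}^Ne_{v_i},\qquad P=\{e+E=0\},\qquad \pi=(h_+,c_{v_1},\dots,c_{v_N}):P\to\mathbb R^{N+1}.$$
*Then $P$ is convex, and $\pi$ is affine and injective.*

The set $P$ is the zero set of a nonnegative convex function, so it is convex. On $P$ we have $h_+=-h_-$ and $c_{v_i}=-c_{-v_i}$, so $\pi$ is affine.

Fix $x\in P$ and let $F=\{z\in P:h_+(z)=h_+(x)\}$. By (5), $F$ is CAT(0). Fix $z\in F$ and an index $i$. By (F4), the functions
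$$h_+,\quad h_-,\quad e_{v_i},\quad\text{and}\quad c_{v_l},\ c_{-v_l}\ \ (l\ne i)$$
are nonincreasing along a $c_{v_i}$-ray and along a $c_{-v_i}$-ray from $z$. The function $e$ and all the $e_{v_l}$ are nonnegative and vanish at $z$. So the listed functions are in fact constant on both rays.

The two rays therefore join to a unit speed curve $\ell:\mathbb R\to F$ with $c_{v_i}(\ell(t))=c_{v_i}(z)-t$. Since $c_{v_i}$ is $1$-Lipschitz, $\ell$ is a line. Call it an *$i$-line*. The other components of $\pi$ are constant on it.

By Lemma 3.3(1), the distance between two $i$-lines is sublinear in both directions. In the CAT(0) space $F$ this distance is convex, hence constant. Thus $F$ is covered by parallel $1$-lines, and $F=\mathbb R\times F_1$ by [BH, II.2.14].

In these coordinates $c_{v_1}(t,y)=-t+\varphi(y)$ for some function $\varphi$. The Lipschitz bound gives
$$t+\varphi(y)-\varphi(y')\le\sqrt{t^2+|yy'|^2}.$$
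Letting $t\to\infty$ shows that $\varphi$ is constant. So we may take $F_1$ to be the level set of $c_{v_1}$ in $F$ through $x$. It is CAT(0), and it is covered by $i$-lines for each $i\ge2$. Repeating the argument, we obtain
$$F\cong\mathbb R^N\times\pi^{-1}(\pi(x)).$$

If the convex set $\pi^{-1}(\pi(x))$ had two points, then $F$ would contain a Euclidean $(N+1)$-ball. This contradicts the choice of $N$ and completes Step 1.

**Step 2: a larger flat.** *Some model contains a framed $(N+1)$-flat $V$ on which $e=0$, the functions $h$ and $h_+$ are linear, and $h_+$ is not identically zero.*

By the choice of $N$ and (F1), there is a model $Z$ with a framed flat $W$ as in Step 1. Apply Lemma 4.1 in the space $Z_0$ to the potential $h_+$, which vanishes on $W$. It shows that $E$ is not sharp along $W$ in $Z_0$. Hence $e+E$ is not sharp along $W$ in $Z$. By (F3), after passing to a rescaled limit we may assume that $P\ne W$.

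We have $\pi(W)=\{0\}\times\mathbb R^N$, and $\pi$ is injective. So the convex set $\pi(P)$ has dimension $N+1$. By Step 1 and [HL], $P$ is isometric to a convex subset of a normed space. Straight segments in that space are geodesics, so $\pi$ is an injective affine map in the usual linear sense. Therefore $P$ has affine dimension $N+1$, and it has nonempty interior in its affine hull.

The norm on this hull satisfies the Ptolemy inequality on an open set, hence everywhere by scaling. By [S], it is Euclidean. The convex function $h|_P$ is differentiable at some interior point of $P$, and $h_+|_P$ is affine and nonconstant. Applying (F1) to a small ball about that point completes Step 2.

**Step 3: the linear functions have norm one.** Take $Z$ and $V$ from Step 2, and write
$$h|_V=\langle u,\cdot\rangle,\qquad h_\pm|_V=\pm\langle u_+,\cdot\rangle .$$
The hyperplane $W=u_+^\perp\subset V$, with the potentials $c_v$ for $v\in W$, is a framed $N$-flat as in Step 1. Define $E$, $P$ and $\pi$ accordingly. Then $V\subset P$ and $\pi(V)=\mathbb R^{N+1}$. By injectivity, $P=V$.

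By (F2), the same reasoning applies in every rescaled limit with base points in $V$. So (F3) shows that $e+E$ is sharp along $V$.

In particular, $E$ is sharp along $V$ in the space $Z_0$. Lemma 4.1, applied to $h_+$ in $Z_0$, gives $\|u_+\|=1$.

We may now change the framing of $V$ in $Z$ by setting $c_{-u_+}=h_+$ and $c_{u_+}=h_-$. This leaves $E$ unchanged, and $e$ becomes $e_{u_+}$. The sharp function $e+E$ is thus a finite sum of functions $e_v$. Lemma 4.1, applied to $h$ in $Z$, gives $\|u\|=1$.

Finally, $\|\alpha u+\beta u_\pm\|$ is the Lipschitz constant of $\alpha h+\beta h_\pm$ on $V$. By the definition of a model, it is at most $\operatorname{Lip}(\alpha b+\beta b_\pm)$. ∎

## 6. Proofs of the theorems

**Proposition 6.1.** *Let $X$ be a geodesic $\mathrm{PT}_\kappa$ space. Let $x$ be an interior point of the side $[q_-,q_+]$ of a geodesic triangle with third vertex $p$. Suppose that the blow-up of $X$ at $x$ belongs to $\mathcal C_n$. Then $|px|$ is at most the corresponding distance in the comparison triangle of curvature $\kappa$.*

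*Proof.* We may assume that $p\ne x$. Put
$$A=|px|,\qquad B_\pm=|q_\pm x|,\qquad C_\pm=|pq_\pm|.$$
Let $Y$ be the blow-up at $x$, and let $b,b_\pm$ be the potentials induced by $d_p,d_{q_\pm}$. By the triangle inequality, $b_++b_-\ge0$, with equality at the base point.

Let $y=(y_j)$ and $z=(z_j)$ be points of $Y$. In $X$ we have
$$s(|py_j|)\,s(|q_\pm z_j|)-s(|pz_j|)\,s(|q_\pm y_j|)\le s(C_\pm)\,s(|y_jz_j|).$$
Multiply by $j$ and pass to the limit along $\omega$. Writing $\dot s$ for the derivative of $s$, we get
$$\dot s(A)s(B_\pm)\big(b(y)-b(z)\big)-s(A)\dot s(B_\pm)\big(b_\pm(y)-b_\pm(z)\big)\le\dot s(0)s(C_\pm)\,|yz|.$$
This bounds the Lipschitz constant of a linear combination of $b$ and $b_\pm$. By Proposition 5.1, there are unit vectors $u$ and $u_+=-u_-$ with
$$\big\|\dot s(A)s(B_\pm)\,u-s(A)\dot s(B_\pm)\,u_\pm\big\|\le\dot s(0)s(C_\pm).\tag{6}$$
Put $\tau=\langle u,u_+\rangle$.

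For $\kappa=0$, squaring (6) gives
$$C_\pm^2\ge A^2+B_\pm^2\mp2AB_\pm\tau .$$
Eliminating $\tau$, we obtain
$$B_-C_+^2+B_+C_-^2\ge(B_++B_-)(A^2+B_+B_-).\tag{7}$$

For $\kappa=-1$, squaring (6) and using the half-angle formulas gives
$$\cosh C_\pm\ge\cosh A\cosh B_\pm\mp\tau\sinh A\sinh B_\pm .$$
Eliminating $\tau$, we obtain
$$\sinh B_-\cosh C_++\sinh B_+\cosh C_-\ge\sinh(B_++B_-)\cosh A.\tag{8}$$

By the law of cosines in the model plane, (7) and (8) become equalities when $A$ is replaced by the comparison distance. Their right sides are strictly increasing in $A\ge0$. The proposition follows. ∎

A geodesic space is CAT($\kappa$) if this vertex-to-side comparison holds for all triangles [BH, II.1.7].

*Proof of Theorem C.* If $X\in\mathcal C_n$, then all its blow-ups belong to $\mathcal C_n$. By Proposition 6.1, $X$ is CAT(0). This completes the induction. In particular, Proposition 6.1 holds for every $n\ge1$. ∎

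Since CAT($\kappa$) spaces are $\mathrm{PT}_\kappa$, only the converse implications in Theorems A and B need proof.

*Proof of Theorem A.* Let $x\in X$. Choose a closed ball $K$ about $x$ of dimension at most $n$, for some $n\ge1$. In case (1), also choose $K$ compact.

By Lemma 2.1, $K$ is convex, and its geodesics are unique and depend continuously on their endpoints. By Lemma 2.2(3), $K$ has property $(H_n)$.

The blow-ups of $X$ and of $K$ at $x$ coincide. This blow-up is geodesic and has property $(H_n)$. It is Ptolemy, because $j\,s(t/j)\to\dot s(0)\,t$ locally uniformly. So it belongs to $\mathcal C_n$. Thus Proposition 6.1 applies at every point, and $X$ is CAT($\kappa$). ∎

*Proof of Theorem B.* By Theorem A, it suffices to show that each $o\in X$ has a finite-dimensional neighbourhood. Choose $r>0$ such that the closed ball $\bar B(o,3r)$ is compact. Let $Q$ be a finite $r$-net in the sphere of radius $3r$ about $o$. We claim that the continuous map
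$$\bar B(o,r)\to\mathbb R^Q,\qquad x\mapsto(|qx|)_{q\in Q},$$
is injective. By compactness it is then an embedding, which finishes the proof.

Let $x\ne y$ lie in $\bar B(o,r)$. Extend a geodesic from $x$ to $y$ beyond $y$ until it meets the sphere at a point $p$. Choose $q\in Q$ with $|pq|\le r$.

Suppose that $|qx|=|qy|=R$. Then $R\ge2r$. Since $s$ is superadditive and $|px|=|py|+|xy|$, the $\mathrm{PT}_\kappa$ inequality gives
$$s(R)\,s(|xy|)\le s(R)\big(s(|px|)-s(|py|)\big)\le s(|pq|)\,s(|xy|).$$
Hence $R\le|pq|\le r$, a contradiction. ∎

## 7. The hypotheses

**Local compactness is necessary in Theorem A(1).** The following variant of the construction in [FLS] gives a one-dimensional geodesic Ptolemy space that is not CAT(0).

Let $X_0$ consist of two points. To obtain $X_{k+1}$ from $X_k$, attach a new segment of length $|xy|$ between each pair of distinct points $x,y\in X_k$. Regard its point with parameter $t\in[0,1]$ as the measure $(1-t)\delta_x+t\delta_y$. Two points on the same new segment have their distance along that segment. Any other two distinct points $\mu,\nu$ have distance $\iint|zw|\,d\mu(z)\,d\nu(w)$.

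To check the triangle and Ptolemy inequalities, insert finitely many new points into $X_k$, one at a time. On the points already present, the distance function of an inserted point is a convex combination of those of its two neighbours on its segment. Both inequalities are preserved under such combinations.

So $X=\bigcup X_k$ is a geodesic Ptolemy space. Any two distinct points are joined by infinitely many geodesics, so $X$ is not CAT(0).

For fixed $k$ and $j\ge3$, consider the segments added at stage $k$ that have length at least $1/j$. Their subarcs $1/j\le t\le1-1/j$ are pairwise at distance at least $j^{-3}$. The union of these subarcs is therefore closed and one-dimensional. Countably many such sets cover $X\setminus X_0$, so the sum theorem for covering dimension gives $\dim X=1$.

**The remaining case.** I do not know whether finite dimension can be omitted from Theorem A(1). By Theorem B, a proper counterexample cannot be geodesically complete. Moreover, failure of the comparison in Proposition 6.1 is an open condition on $x$. So a proper counterexample must contain a nonconstant geodesic segment none of whose points has a finite-dimensional neighbourhood.
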